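\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{situation}[theorem]{Situation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\makeatletter\let\c@equation=\c@theorem\makeatother
\renewcommand{\theequation}{\thetheorem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Rel}{\mathcal{R}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\tors}{\rho^{(2)}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\tr}{tr}
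\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Sing}{Sing}

\begin{document}
\title{Homotopy invariance of $L^2$-torsion for measured equivalence
relations and for all groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that an invertible matrix over the integral groupoid ring of a
probability measure preserving equivalence relation has
Fuglede--Kadison determinant one. No approximation property is assumed.
In particular the determinant is trivial on the Whitehead group of
every group, and $L^2$-torsion is a homotopy invariant, as L\"uck
conjectured. It also follows that the $L^2$-torsion of a uniformly
contractible complex over an equivalence relation is a coarse
invariant, and that uniformly measure equivalent groups have
proportional $L^2$-torsion. The last statement had been derived from
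the measure-theoretic determinant conjecture, which is now known to be
false.

Keywords: $L^2$-determinant, $L^2$-torsion, homotopy invariance,
measured equivalence relation, uniform measure equivalence\\
MSC: 57Q10 (Primary), 19B28, 37A20, 46L10 (Secondary)
\end{abstract}

\section{Introduction}

Let $\pi$ be a discrete group and $X$ a finite free $\pi$-$CW$-complex,
for instance the universal covering of a finite complex. The cellular
differentials of $X$ are matrices over $\Z\pi$. They act on sums of
copies of $l^2(\pi)$, which are Hilbert modules over the von Neumann
algebra $\NN\pi$. This leads to the following invariants.

\begin{definition}
Let $f$ be a morphism of finitely generated Hilbert modules over a von
Neumann algebra with finite trace $\tr$. With
$F(\lambda)=\tr\chi_{[0,\lambda]}(f^*f)$, its \emph{Fuglede--Kadison
determinant} is given by
\[
 \ln\det f=\frac12\int_{0^+}^\infty\ln\lambda\,dF(\lambda).
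\]
A finite chain complex $C$ of such modules is of \emph{determinant
class} if $\ln\det c_p>-\infty$ for all differentials $c_p$. Its
\emph{$L^2$-torsion} is then
\[
 \tors(C)=-\sum_p(-1)^p\ln\det c_p .
\]
If moreover all $L^2$-Betti numbers vanish, $C$ is
\emph{det-$L^2$-acyclic}.
\end{definition}

The determinant defines a homomorphism $\ln\det\colon Wh(\pi)\to\R$. A
homotopy equivalence of det-$L^2$-acyclic complexes changes $\tors$ by
the value of this homomorphism on its Whitehead torsion
\cite[Theorem 3.96]{Lbook}. Homotopy invariance of $L^2$-torsion thus
amounts to the following conjecture of L\"uck \cite{L94a},
\cite[Conjecture 3.94]{Lbook}.

\begin{conjecture}\label{conj}
For every group $\pi$ and every $A\in Gl(n,\Z\pi)$ we have $\det A=1$.
\end{conjecture}

It was proved for residually finite groups by L\"uck \cite{L94b}, for
amenable groups by Mathai and Rothenberg \cite{MR}, and for residually
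amenable groups by Clair \cite{Clair}. Schick \cite{Schick} observed
that it follows from the inequality $\det A\ge1$ for all integral
matrices, the \emph{determinant conjecture}, and he proved this
inequality for a large class of groups. Elek and Szab\'o \cite{ES}
extended it to all sofic groups. Conjecture \ref{conj} also follows
from the Farrell--Jones conjecture for suitable subquotients of $\pi$;
see Hughes and L\"uck \cite[Theorem 2.7]{HL}.

The determinant conjecture was recently disproved \cite{OAIdet}, by an
integral matrix which is even invertible over $\Q\pi$. A proof of
Conjecture \ref{conj} therefore has to use that the inverse is integral
as well.

We work in a setting in which no group is present. L\"uck, Sauer and
Wegner \cite{LSW} introduced it in order to study $L^2$-torsion under
measure equivalence.

\begin{definition}
A \emph{measured equivalence relation} is a Borel equivalence relation
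$\Rel$ with countable classes on a standard probability space
$(\Omega,\mu)$ which preserves $\mu$. Its \emph{integral groupoid ring}
$\Z\Rel$ consists of the bounded Borel functions $\Rel\to\Z$ which,
regarded as matrices, have a uniformly bounded number of nonzero
entries in each row and column. It is a subring of the von Neumann
algebra $\NN\Rel$, whose trace is $\tr f=\int f(x,x)\,d\mu(x)$.
\end{definition}

Our main result is:

\begin{theorem}\label{main}
Let $\Rel$ be any measured equivalence relation. Then every
$A\in Gl(n,\Z\Rel)$ satisfies $\det A=1$. The same holds for every
integral isomorphism between based modules over $\Rel$ (Definition
\ref{based}).
\end{theorem}

\begin{theorem}\label{groups}
Conjecture \ref{conj} is true. If $f\colon X\to Y$ is a $\pi$-homotopy
equivalence of finite free $\pi$-$CW$-complexes and $X$ is of
determinant class, then so is $Y$, and
\[
 \tors(X)-\tors(Y)=\sum_p(-1)^p\ln\det H^{(2)}_p(f).
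\]
In particular $\tors(X)=\tors(Y)$ if $X$ is det-$L^2$-acyclic.
\end{theorem}
\begin{proof}
The entries of $A$ and $A^{-1}$ involve only a finitely generated
subgroup, so we may assume that $\pi$ is countable. The Bernoulli
action on $[0,1]^\pi$ is essentially free. If $\Rel$ is its orbit
relation, the inclusion $\Z\pi\subset\Z\Rel$ preserves traces, hence
determinants. So Theorem \ref{main} gives $\det A=1$. The remaining
statements follow from \eqref{torsformula} below.
\end{proof}

Not every measured equivalence relation comes from a free action of a
group \cite{Furman}. In Section \ref{sec:coarse} we apply Theorem
\ref{main} to complexes over an arbitrary relation and obtain:

\begin{theorem}\label{coarse}
Let $\Sigma$ and $\Sigma'$ be coarsely equivalent, uniformly
contractible $\Rel$-complexes. If $\Sigma$ is det-$L^2$-acyclic, then
so is $\Sigma'$, and $\tors(\Sigma)=\tors(\Sigma')$.
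\end{theorem}

\begin{corollary}\label{ume}
Let $G$ and $H$ be groups with finite classifying spaces which are
uniformly measure equivalent with index $I(G,H)$. If $EG$ is
det-$L^2$-acyclic, then so is $EH$, and
\[
 \tors(EG)=I(G,H)\cdot\tors(EH).
\]
\end{corollary}

This applies, for example, to two cocompact lattices with finite
classifying spaces in the same second countable locally compact group.
In \cite[Theorem 1.10]{LSW} the formula is proved under the assumption
that $\det A\ge1$ for all integral matrices over all free actions of
$G$. By \cite{OAIdet} there are groups for which that assumption fails.

\begin{remark}
The proof of Theorem \ref{main} runs as follows. The supports of $A$
and $A^{-1}$ define a graph of bounded degree. We replace each vertex
by the contractible space of all histories of a walker who has just
arrived there. This turns $A$ into a much larger matrix $U$ with the
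same determinant, which acts on the distant past only by a short delay
(Section \ref{sec:transfer}). The heart of the argument is to put time
markers on all histories, in such a way that markers are well separated
and every history which travels far has one (Sections \ref{sec:centres}
and \ref{sec:markers}). Cutting along the markers makes $U$ triangular.
All diagonal blocks but one are sums of finite matrices. The last block
belongs to the histories which stay in a bounded region. It has very
small propagation over a complex of bounded dimension, and this case is
treated first (Section \ref{sec:small}).
\end{remark}

\begin{remark}
Several ideas are borrowed. Gaining control by a transfer and a flow is
the method of Farrell and Jones \cite{FJ}; for the algebraic transfer
compare \cite{BLR}. Section \ref{sec:small} is a measurable variant of
arguments of Quinn \cite{Quinn} and Pedersen and Weibel \cite{PW}.
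Markers play a similar role in the theory of mean dimension
\cite{Lind}. Section \ref{sec:centres} rests on the principle that
families of paths in a graph of bounded degree are thin in high
dimensions. To our knowledge this was first exploited in the recent
proof of the Bass conjecture \cite{OAIbass}; it has older relatives in
\cite{Gromov,Pap}. No result of the papers just named is used here. The
sampling argument in Section \ref{sec:centres} is due to Maurey
\cite{Pisier}.
\end{remark}

\section{Based modules and their determinants}

Fix a measured equivalence relation $\Rel$ on $(\Omega,\mu)$ and a
Borel linear order on $\Omega$. Invariant null sets are discarded
without mention.

\begin{definition}\label{based}
A \emph{based module} is a Borel set $Z\subset\Omega\times\{1,\dots,n\}$
for some $n$. Its points are called \emph{basis elements}, and
$p\colon Z\to\Omega$ is the projection. A \emph{matrix}
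$U\colon Z\to Z'$ over a commutative ring $R$ is a Borel function
$U(z',z)\in R$ on the pairs with $(p(z'),p(z))\in\Rel$ which takes
finitely many values and has a uniformly bounded number of nonzero
entries in each row and column. It is \emph{integral} if $R=\Z$. An
\emph{isomorphism} is a matrix whose inverse is again a matrix in this
sense.

The \emph{support graph} of $U$ is the bipartite graph joining $z$ to
$z'$ when $U(z',z)\neq0$. We call $U$ \emph{block finite} if the
components of this graph have uniformly bounded size.
\end{definition}

Based modules and matrices form an additive category. An integral
matrix induces a morphism of Hilbert $\NN\Rel$-modules. The trace of an
endomorphism $f$ is $\int\sum_{p(z)=x}\langle fz,z\rangle\,d\mu(x)$.

\begin{lemma}\label{D}
For integral isomorphisms the following holds.
\begin{enumerate}
\item[(D1)] $\det(UV)=\det U\cdot\det V$.
\item[(D2)] If $U$ is block triangular and its finitely many diagonal
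 blocks are isomorphisms, then $\det U$ is the product of their
 determinants.
\item[(D3)] If $U$ is block finite, then $\det U=1$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first two properties are standard \cite[Theorem 3.14]{Lbook}. In
(D3), each component of the support graph carries a matrix in some
$Gl(k,\Z)$. Hence the diagonal entries of $\ln(U^*U)$ sum to zero over
each component. Since $\mu$ is invariant, averaging the diagonal entries
over components does not change the trace.
\end{proof}

Let $(E,d)$ be a finite chain complex of based modules and integral
matrices with a chain contraction $\Gamma$. Put
\[
 t(E)=\ln\det(d+\Gamma\colon E_{\rm odd}\to E_{\rm ev}).
\]
For a chain homotopy equivalence $f$ put $t(f)=t(\cone f)$. As in the
theory of Whitehead torsion, (D1) and (D2) imply that $t(E)$ does not
depend on $\Gamma$ and that $t(gf)=t(g)+t(f)$. If $f\colon C\to C'$ is a
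chain homotopy equivalence and $C$ is of determinant class, then so is
$C'$, and
\begin{equation}\label{torsformula}
 t(f)=\tors(C')-\tors(C)+\sum_p(-1)^p\ln\det H_p^{(2)}(f).
\end{equation}
See \cite[Theorem 3.35 and Lemma 3.41]{Lbook}. The proofs given there
work for every finite von Neumann algebra; compare \cite{LR}.

An \emph{extension} of $\Rel$ is a measured equivalence relation
together with a measure preserving map to $\Omega$ which sends classes
bijectively onto classes. Based modules and matrices pull back to an
extension, and traces and determinants do not change.

\begin{situation}\label{graph}
In Sections \ref{sec:small} to \ref{sec:transfer} we are given a Borel
graph on $\Omega$ with edges in $\Rel$ in which every vertex has at most
$q-1$ neighbours, where $q\ge2$. Its components are called
\emph{leaves}, and $d(\cdot,\cdot)$ is the path metric on a leaf. A
\emph{walk} may pause at a vertex. There are at most $q^r$ walks of
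length $r$ from a given vertex, so the ball $B(x,r)$ has at most $q^r$
points. By \cite[Proposition 4.6]{KST} there is, for every $r$, a Borel
colouring of $\Omega$ with $q^r$ colours in which distinct points at
distance at most $r$ have different colours.
\end{situation}

\section{Small propagation}\label{sec:small}

\begin{definition}
A \emph{$D$-placement} of a based module $Z$ is a Borel assignment of a
probability measure $b(z)$ on the leaf of $p(z)$ to each $z\in Z$. The
support of $b(z)$ must have diameter at most $D$ and lie within a
uniformly bounded distance of $p(z)$. Distances between basis elements
are measured by $\norm{b(z)-b(z')}_1$. The \emph{propagation} of a
matrix $U$ between placed modules is the supremum of these distances
over all pairs with $U(z',z)\ne0$.
\end{definition}

\begin{proposition}\label{small}
There is $\varepsilon>0$, depending only on $q$ and $D$, with the
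following property. If $U$ is an integral isomorphism between
$D$-placed modules and both $U$ and $U^{-1}$ have propagation at most
$\varepsilon$, then $\det U=1$.
\end{proposition}

For the proof, colour $\Omega$ with $m=q^{2D}$ colours so that distinct
points at distance at most $2D$ have different colours. Let
$b_i(z)\in[0,1]$ be the mass which $b(z)$ gives to the colour $i$. Each
$b_i$ is $1$-Lipschitz. If $\norm{b(z)-b(z')}_1<2$, the two supports
meet, so the colouring is injective on their union, and
\begin{equation}\label{isom}
 \norm{b(z)-b(z')}_1=\sum_{i=1}^m\abs{b_i(z)-b_i(z')}.
\end{equation}

A placed module is \emph{$(j,r)$-thin} if, for each $i>j$, the values of
$b_i$ on it lie in an interval of length $r$. An isomorphism is
\emph{$s$-local} if each component of its support graph has diameter at
most $s$. For $s<2$ this implies that it is block finite. A \emph{copy}
of a basis element is a new basis element with the same $p$ and $b$.

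The induction requires more general coefficients. By a \emph{Laurent
ring} we mean a ring $\Z[t_1^{\pm1},\dots,t_k^{\pm1}]$ with $k\ge0$.
Every finitely generated projective module over a Laurent ring is
stably free \cite{BHS}.

\begin{lemma}\label{ST}
For $0\le j\le m$ there are constants $C_j,C_j'\ge1$, depending only on
$j$ and $m$, such that the following holds over every Laurent ring $R$.
\begin{enumerate}
\item[$(S_j)$] Let $U\colon Z\to Z'$ be an isomorphism such that
 $U^{\pm1}$ have propagation at most $r$ and $Z\oplus Z'$ is
 $(j,r)$-thin. If $C_jr<1$, there is a based module $F$ such that
 $U\oplus\id_F$ is a product of $2^j$ isomorphisms which are
 $C_jr$-local.
\item[$(T_j)$] Let $e$ be an idempotent matrix of propagation at most
 $r$ on a $(j,r)$-thin module. If $C_j'r<1$, there are based modules
 $F,F'$ and an isomorphism $\im(e)\oplus F\to F'$ such that it and its
 inverse are given by matrices of propagation at most $C_j'r$.
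\end{enumerate}
All new modules consist of copies of the given basis elements.
\end{lemma}
\begin{proof}
\emph{Proof of $(S_0)$.} Take $C_0=m+1$. Let $z_0,z_1,\dots$ be a path
in the support graph. If $z_n$ is within $mr$ of $z_0$, then $z_{n+1}$
is within $(m+1)r<1$ of $z_0$. By \eqref{isom} and thinness it is then
within $mr$ of $z_0$. So $U$ itself is $mr$-local.

\emph{$(S_j)$ implies $(T_j)$.} Put $n=2^j$ and $s=C_jr$. Apply $(S_j)$
over $R[t^{\pm1}]$ to $te+1-e$, whose inverse is $t^{-1}e+1-e$. After
replacing $e$ by $e\oplus0$ and multiplying the factors by powers of
$t$, we have
\[
 t^a(te+1-e)=V_1\cdots V_n,\qquad V_i\colon Z_i\to Z_{i-1},\quad Z_n=Z_0 ,
\]
where $a\ge0$ and the $V_i$ are $s$-local with entries in $R[t]$.

On each class of $\Rel$ let $Z_i[t]$ be the free $R[t]$-module on $Z_i$,
and let $\chi$ be the projection of $Z_i[t^{\pm1}]$ onto $Z_i[t]$ which
kills the negative powers of $t$. The $R$-linear map
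$\pi_i=1-V_i\chi V_i^{-1}$ on $Z_{i-1}[t]$ is an idempotent with kernel
$V_iZ_i[t]$. It kills all high powers of $t$, and its image $Q_i$
involves only boundedly many powers of $t$. So $Q_i$ is the image of an
idempotent matrix over $R$ on finitely many copies of $Z_{i-1}$. This
matrix is a sum of finite blocks of diameter at most $s$.

Iterating $Z_{i-1}[t]=Q_i\oplus V_iZ_i[t]$ shows that
\[
 Q_1\oplus V_1Q_2\oplus\dots\oplus V_1\cdots V_{n-1}Q_n
\]
is a complement to $V_1\cdots V_nZ_0[t]$ in $Z_0[t]$. Another complement
is
\[
 Q=Z_0\oplus tZ_0\oplus\dots\oplus t^{a-1}Z_0\oplus t^a\im(e),
\]
and the projection $\pi_0$ onto $Q$ has propagation at most $r$. Hence
$Q\cong\bigoplus_iQ_i$. The isomorphism and its inverse have the
components
\[
 \pi_i\,\chi V_{i-1}^{-1}\cdots\chi V_1^{-1}\pi_0
 \qquad\text{and}\qquad \pi_0V_1\cdots V_{i-1}\pi_i ,
\]
which have propagation at most $(n+1)s$.

Each finite block of $Q_i$ is a projective $R$-module, hence stably
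free. After ordering the bases with the Borel order, only finitely many
different blocks occur. Choose a stable trivialization for each of
them, using copies of basis elements of the block. This proves $(T_j)$
with $C_j'=(2^j+2)C_j$.

\emph{$(S_{j-1})$ and $(T_{j-1})$ imply $(S_j)$.} For $h\in3r\Z$ let
$\chi_h$ be the coordinate projection onto $\{b_j>h\}$, and let
$Z_h'=\{z\in Z':\abs{b_j(z)-h}\le r\}$. These modules are disjoint, and
only finitely many are nonempty. The rows and columns of
$U\chi_hU^{-1}$ outside $Z_h'$ agree with those of $\chi_h$. So
$U\chi_hU^{-1}$ restricts to an idempotent $e_h$ on $Z_h'$. It has
propagation at most $2r$, and $Z'_h$ is $(j-1,2r)$-thin. Applying
$(T_{j-1})$ to $e_h$ and to $1-e_h$ gives an isomorphism
\[
 V_h\colon Z_h'\oplus F_h^+\oplus F_h^-\to E_h^+\oplus E_h^-
\]
which maps $\im(e_h)\oplus F_h^+$ onto $E_h^+$ and
$\im(1-e_h)\oplus F_h^-$ onto $E_h^-$. Here $V_h^{\pm1}$ have
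propagation at most $2C'_{j-1}r$. Let $V$ be the sum of all $V_h$ and
of the identity on the rest of $Z'$, and let $F$ be the sum of all
$F_h^\pm$.

For $h'=h+3r$, the idempotent $U(\chi_h-\chi_{h'})U^{-1}$ is the sum of
$e_h$, of $1-e_{h'}$, and of the identity on $\{h+r<b_j<h'-r\}$.
Therefore $V(U\oplus\id_F)$ is a direct sum of isomorphisms
\[
 \{h<b_j\le h'\}\oplus F_h^+\oplus F_{h'}^-\longrightarrow
 E_h^+\oplus\{h+r<b_j<h'-r\}\oplus E_{h'}^- .
\]
These summands, and also the $V_h^{-1}$, satisfy the hypotheses of
$(S_{j-1})$ with $(2C_{j-1}'+5)r$ in place of $r$. After a further
stabilization, both $V^{-1}$ and $V(U\oplus\id_F)$ are thus products of
$2^{j-1}$ local isomorphisms. This gives $(S_j)$ with
$C_j=(2C_{j-1}'+5)C_{j-1}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{small}]
Every module is $(m,r)$-thin. Take $\varepsilon=1/(2C_m)$. By $(S_m)$
over $\Z$, some $U\oplus\id_F$ is a product of block finite
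isomorphisms. Now use Lemma \ref{D}.
\end{proof}

\section{Random centres}\label{sec:centres}

\begin{definition}
A \emph{path} is a right continuous step function $\gamma$ from $\R$ to
a leaf such that, for all $s\le t$, the lengths of its jumps at times in
$[s,t]$ add up to at most $t-s+2$. In particular
$d(\gamma(s),\gamma(t))\le\abs{t-s}+2$.

Given an integer $L$ and a bounded function $\xi$ on $\Omega$, define
for $y$ in the leaf of $\gamma$
\[
 u_y(\gamma,t)=\xi(y)-\frac1L\int_t^{t+L}d(y,\gamma(s))\,ds,\qquad
 u(\gamma,t)=\max_yu_y(\gamma,t).
\]
\end{definition}

One should think of the maximizing $y$ as a centre of the path near the
time $t$. A path can make about $L$ jumps in time $L$. The next lemma
says that the number of centres can be kept much smaller, for all paths
at once. It is the first of two key steps.

\begin{lemma}\label{centres}
Let $0<\eta\le\frac12$. There are $0<\delta\le\frac14$, an integer $L$
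and, after passing to an extension of $\Rel$, a Borel function
$\xi\colon\Omega\to[0,L]$ with finitely many values, such that for every
path $\gamma$ and every interval $J$ of length $L$, at most $\eta L$
points $y$ satisfy
\[
 \max_{t\in J}u_y(\gamma,t)\ge\max_{t\in J}u(\gamma,t)-2\delta .
\]
\end{lemma}
\begin{proof}
Put $\beta=26\ln q$. Choose $\delta\le\frac14$ such that $1/\delta$ is an
integer and
\[
 (18\beta e^{7\beta}\delta)^\eta\le q^{-27}.
\]
Then choose $L$ large and put $k=\lfloor\eta L\rfloor+1\le L$. To begin
with, let the $\xi(y)$, for $y$ in a fixed leaf, be independent with
$\Pr(\xi(y)>a)=e^{-\beta a}$ for $a\ge0$.

\emph{Step 1: the bad events.} A \emph{history} at $x$ consists of a
walk $x=x_0,\dots,x_{3L}$ and times
$0\le\tau_1\le\dots\le\tau_{3L}\le2L$. On $[0,2L)$, every path with
$\gamma(0)=x$ is obtained from some history by stepping from $x_{j-1}$
to $x_j$ at time $\tau_j$. For $0\le t\le L$, its average distance from
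$y$ during $[t,t+L]$ is
\[
 D_{y,t}(\tau)=d(y,x)+\frac1L\sum_{j=1}^{3L}\epsilon_{y,j}\,\phi_t(\tau_j).
\]
Here $\epsilon_{y,j}=d(y,x_j)-d(y,x_{j-1})\in[-1,1]$, and $\phi_t(s)$ is
the length of $[t,t+L]\cap[s,\infty)$, which is $1$-Lipschitz in both
$s$ and $t$. Put $D_y(\tau)=\min_{0\le t\le L}D_{y,t}(\tau)$. Then
$\abs{D_y(\tau)-d(y,x)}\le3L$.

Let $B=B(x,8L)$. Let $E_x$ be the event that $\xi(y)>L$ for some
$y\in B$, or that there are a history at $x$ and a set $Y\subset B$ of
$k$ points with
\begin{equation}\label{tie}
 \xi(y)-D_y(\tau)\ge\max_{y'\in B}\bigl(\xi(y')-D_{y'}(\tau)\bigr)-3\delta
 \qquad\text{for all }y\in Y .
\end{equation}
We will show that $\Pr(E_x)\le2q^{-18L}$. The first alternative has
probability at most $q^{8L}e^{-\beta L}=q^{-18L}$.

The \emph{type} of a history consists of its walk and the integers
$n_j=\lfloor\tau_j\rfloor$. There are at most
$q^{3L}\binom{5L}{3L}\le q^{8L}$ types. For all histories of one type we
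have $\abs{D_y(\tau)-D_y(n)}\le3$.

\emph{Step 2: a small net.} Fix a type and a set $Y$ of $k$ points. We
claim that there is a set of at most $(3L/\delta)^P$ vectors
$v\in\R^Y$, where
\[
 P=\lceil18\delta^{-2}\ln(5L^2/\delta)\rceil ,
\]
such that each vector $(D_y(\tau))_{y\in Y}$ is within $7\delta$ of one
of them in every coordinate.

Restricting $t$ to $\delta\Z$ changes $D_y$ by at most $3\delta$. So
does rounding all $\tau_j$ down to $\delta\Z$. Now
$D_{y,t}(\tau)-D_{y,t}(n)$ is the mean over $j$ of the numbers
\[
 3\epsilon_{y,j}\bigl(\phi_t(\tau_j)-\phi_t(n_j)\bigr)\in[-3,3].
\]
Sample $P$ indices $j$ independently and uniformly. By Hoeffding's
inequality, the sample mean differs from the true mean by more than
$\delta$ with probability at most $2e^{-P\delta^2/18}$. There are at
most $2L^2/\delta$ pairs $(y,t)$, so some sample is accurate to within
$\delta$ for all of them. A sample is described by $P$ pairs
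$(j,\tau_j-n_j)$, each of which has $3L/\delta$ possible values. This
proves the claim.

\emph{Step 3: the probability of \eqref{tie}.} Suppose that
\eqref{tie} holds and $\xi\le L$ on $B$. The maximum in \eqref{tie} lies
in $[-3L,L]$; round it up to $h\in\delta\Z$. Put $a_y=h+D_y(n)+3$. This
number depends only on $y$, $h$ and the type. Let $v$ be a vector of the
net close to $(D_y(\tau))_{y\in Y}$. Then $\xi(y)\le a_y$ for all
$y\in B$, and
\[
 \xi(y)\in I_y:=[h+v_y-11\delta,\,h+v_y+7\delta]\cap[a_y-7,\infty)
 \qquad\text{for }y\in Y .
\]
Put $p_y=\Pr(\xi(y)>a_y)$. On $[a_y-7,\infty)$ the density of $\xi(y)$
is at most $\beta e^{7\beta}p_y$. For fixed type, $h$, $Y$ and $v$, the
probability of these conditions is therefore at most
\[
 (18\beta e^{7\beta}\delta)^k\prod_{y\in Y}p_y\prod_{y\in B\setminus Y}(1-p_y).
\]
The product of the $p_y$ and $1-p_y$ is the probability that $Y$ is
exactly the set where $\xi(y)>a_y$. Its sum over all $Y$ is at most $1$.
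So the total probability is at most
\[
 q^{8L}\cdot(4L/\delta+1)(3L/\delta)^P\cdot q^{-27L}.
\]
Since $\delta$ is fixed, the middle factor is $\exp(O(\ln^2L))$, hence
at most $q^L$ for large $L$. This proves $\Pr(E_x)\le2q^{-18L}$.

\emph{Step 4: avoiding all bad events.} We use the theorem of Moser and
Tardos \cite[Theorem 1.2]{MT} in the following form. Consider finitely
many events determined by finitely many independent variables. Suppose
that each shares variables with at most $\Delta\ge1$ others and has
probability at most $1/(e(\Delta+1))$. As long as one of the events
holds, choose such an event by any rule and resample its variables. Then
each event is resampled at most $1/\Delta$ times in expectation. For
large $L$ this applies to every finite family of events $E_x$, with
$\Delta=q^{16L}$.

Pass to the Bernoulli extension of $\Rel$ whose points are pairs
$(x,\omega)$, where $\omega$ assigns to each point of the class of $x$
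an infinite sequence of independent samples of our distribution. Colour
$\Omega$ with finitely many colours so that distinct points at distance
at most $16L$ have different colours, and cycle through the colours. In
each round, for all $x$ of the current colour such that $E_x$ holds,
replace the values of $\xi$ on $B(x,8L)$ by the next samples. These
balls are disjoint.

What happens at $x$ in finitely many rounds depends only on a finite
ball. It agrees with an initial part of a run of the Moser--Tardos
procedure for the finitely many events in a larger ball. So the expected
total number of resamplings of $E_x$ is at most $1$. Almost surely, each
value of $\xi$ is thus changed only finitely often. No $E_x$ holds in
the limit, since it would otherwise be resampled infinitely often. The
limit is a Borel function $\xi$ on the extension, with values in
$[0,L]$.

Finally round $\xi$ down to $\delta\Z$. To verify the assertion, we may
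assume that $J=[0,L]$; put $x=\gamma(0)$. Then $\max_Ju_y=\xi(y)-D_y$.
This is at least $-3L$ for $y=x$, and less than $-3L-1$ for
$y\notin B(x,8L)$. So only points of $B(x,8L)$ matter. If $k$ of them
were within $2\delta$ of the maximum, \eqref{tie} would hold for the
unrounded function.
\end{proof}

\section{Markers}\label{sec:markers}

We come to the second key step. It is essential that the constant $D$
below does not depend on $K$.

\begin{proposition}\label{markers}
Let $c\ge4$ be an integer. After passing to an extension of $\Rel$ there
are a Borel function $\xi$ with finitely many values and an integer $D$
with the following property. For every sufficiently large integer $K$
there is a rule which assigns to each path $\gamma$ a set
$M(\gamma)\subset\R$ of \emph{markers}, such that:
\begin{enumerate}
\item[(M1)] The rule commutes with translations of time, and distinct
 markers of a path are at least $c$ apart.
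\item[(M2)] Whether $t\in M(\gamma)$ depends only on the restriction of
 $\gamma$ to $[t-W,t+W]$, where $W=20K$, and on the graph and $\xi$
 within a bounded distance of $\gamma(t)$. The condition is closed in
 $(\gamma,t)$ for convergence in measure on bounded intervals. For a
 given sequence of visited vertices it is semialgebraic in $t$ and the
 jump times.
\item[(M3)] If $\gamma$ has no marker in $[a,a+K)$, then
 $\gamma([a,a+K])$ has diameter at most $D$.
\end{enumerate}
\end{proposition}
\begin{proof}
Apply Lemma \ref{centres} with $\eta=1/(40c)$ and put
$N=\lfloor\eta L\rfloor$. Then $N\ge1$, since the maximum in that lemma
is attained, and $L\ge40cN$. We suppress $\gamma$ from the notation and
write $r_+=\max(r,0)$.

\emph{Step 1: selecting centres.} Define
\[
 u^*(t)=\max_{\abs{s-t}\le L}u(s),\qquad
 \sigma_y(t)=\min\Bigl\{1,\Bigl(2-\frac{u^*(t)-u_y(t)}{\delta}\Bigr)_+\Bigr\}.
\]
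With $L'=2L(2L+2)/\delta$ and $R=3L+5$ we have:
\begin{enumerate}
\item[(a)] On an interval of length $L$, at most $N$ of the functions
 $\sigma_y$ are not identically zero.
\item[(b)] Every interval of length $L'$ contains a time $t$ with
 $\sigma_y(t)=1$ for some $y$.
\item[(c)] If $\sigma_y(t)>0$, then $d(y,\gamma(t))\le R$.
\end{enumerate}
Property (a) is Lemma \ref{centres}, because $u^*(t)\ge\max_Ju$ for
$t\in J$. For the other two note that $-L-2\le u\le L$. To get (b), start
in the middle of the interval. As long as $u(t)<u^*(t)-\delta$, move by
at most $L$ to a time where $u$ is larger by more than $\delta$. This
stops after at most $(2L+2)/\delta$ moves. In (c), the average distance
of $y$ from $\gamma$ during $[t,t+L]$ is at most $2L+3$, which gives the
claim.

\emph{Step 2: the rule.} Let $K\ge L'+4L$ and $\theta=1/(8K)$. For a
continuous function $f\colon\R\to[0,1]$ put
\[
 \hat f(t)=\max_{s\le t}\bigl(f(s)-\theta(t-s)\bigr).
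\]
This is a continuous function with $f\le\hat f\le1$, and only times
$s\ge t-8K$ matter. On an interval where $\hat f>f$, the maximum is not
attained at a time inside the interval. So $\hat f$ is linear there,
with slope $-\theta$. Now define
\begin{align*}
 e_y(t)&=\min\Bigl\{\max_{\abs{s-t}\le2L}\sigma_y(s),\
 \min_{\abs{s-t}\le L}(\hat\sigma_y-\sigma_y)(s),\
 \bigl(1-\dist(\hat\sigma_y(t)/\theta,L\Z)\bigr)_+\Bigr\},\\
 h(t)&=\max_ye_y(t),\\
 M(\gamma)&=\bigl\{t:\ \hat h(t)/\theta\in c\Z\text{ and }
 \hat h(s)=\hat h(t)-\theta(s-t)\text{ for }\abs{s-t}\le c\bigr\}.
\end{align*}
Two markers at distance at most $c$ differ by a multiple of $c$, which
gives (M1). The functions $u_y$ are continuous in $(\gamma,t)$ and
piecewise linear in $t$ and the jump times. All other functions arise
from them by piecewise linear operations and by extrema over bounded
time intervals and finitely many nearby $y$. This gives (M2); for the
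last assertion use the Tarski--Seidenberg theorem.

\emph{Step 3: gaps.} We claim that every interval $J$ of length $L$
contains an interval of length $3c$ on which $h$ vanishes. If
$e_y(t)>0$ for some $t\in J$, then $\sigma_y$ is nonzero somewhere
within $2L$ of $J$. By (a) there are at most $5N$ such $y$. For each of
them $\hat\sigma_y>\sigma_y$ on all of $J$, so $\hat\sigma_y/\theta$ has
slope $-1$ on $J$. The third term in $e_y$ then shows that
$\{e_y>0\}\cap J$ is covered by two intervals of length $2$. Thus
$\{h>0\}\cap J$ is covered by $10N$ intervals of length $2$. The claim
follows from
\[
 (10N+1)\,3c+20N<40cN\le L .
\]

\emph{Step 4: proof of (M3).} Suppose that there is no marker in
$[a,a+K)$. By (b) choose $t_1\in[a,a+L']$ and $y$ with
$\sigma_y(t_1)=1$. Assume that
\[
 d(y,\gamma(t_2))>R+3L+2\qquad\text{for some }t_2\in[t_1,a+K-4L].
\]
By (c), $\sigma_y$ vanishes on $[t_2,t_2+3L]$. Let $t_3$ be the last
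time before $t_2$ with $\sigma_y(t_3)=\frac14$. On $[t_3,t_3+3L]$ we have
$\sigma_y\le\frac14$ and $\hat\sigma_y\ge1-\theta K=\frac78$. So
$\hat\sigma_y/\theta$ has slope $-1$ there, and it takes a value in
$L\Z$ at some $t\in[t_3+L,t_3+2L]$. Then $h(t)\ge e_y(t)\ge\frac14$.

It follows that $\hat h\ge\frac14-\theta L>0$ on $[t,t+L]$. By Step 3
this interval contains a subinterval of length $3c$ on which $h=0$. On
it $\hat h$ has slope $-\theta$, so its middle third contains a marker.
This is a contradiction, as $[t,t+L]\subset[a,a+K)$.

Hence $\gamma$ stays within $R+3L+2$ of $y$ during $[t_1,a+K-4L]$. The
rest of $[a,a+K]$ consists of two intervals of length at most $L'$. So
(M3) holds with $D=2(R+3L+L'+4)$.
\end{proof}

\section{Transfer to the space of paths}\label{sec:transfer}

\begin{situation}\label{trsit}
Let $A\colon Z\to Z'$ be an integral isomorphism. Assume that
$d(p(z),p(z'))\le1$ whenever $A(z',z)\ne0$ or $A^{-1}(z,z')\ne0$. Let
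$c$, $K$, $W$ and the markers be as in Proposition \ref{markers}, and
put
\[
 a=W+K,\qquad T=a+2c+W+1 .
\]
\end{situation}

Let $X_x$ be the set of restrictions to $[0,T)$ of those paths which
equal $x$ at negative times and whose jumps in $[0,t]$ have total length
at most $t$, for every $t\ge0$. We give it the topology of convergence
in measure. The parameter $t$ should be read as age: $\gamma(t)$ is the
position $t$ units of time ago.

The elements of $X_x$ are exactly the step functions given by a walk
$x=x_0,\dots,x_n$ with $n\le T$ and a point of the polytope
\begin{equation}\label{polytope}
 \tau_1\le\dots\le\tau_n\le T,\qquad \tau_j\ge j,\qquad
 \tau_j-\tau_i\ge j-i-1\quad(i<j).
\end{equation}
In particular $X_x$ is compact. The moments
$\int_{\gamma^{-1}(y)}t^i\,dt$, for $y\in B(x,T)$ and $0\le i\le2T$, are
polynomials in the $\tau_j$. They separate the points of $X_x$, because
the difference of two of the indicator functions involved changes sign
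at most $2T$ times. So they identify $X_x$ with a compact semialgebraic
set. The space $X_x$ is contractible: shift each path to the right by
$s\in[0,T]$ and fill the gap with $x$.

\begin{definition}
We call $\gamma'\in X_{x'}$ a \emph{delay} of $\gamma\in X_x$ if, for
some $s\in[0,2]$, we have $\gamma'(t+s)=\gamma(t)$ for all
$t\in[0,T-s)$.

For $d(x,x')\le1$, let $f_{x'x}\colon X_x\to X_{x'}$ shift a path by $1$
and fill the gap with $x'$. For $0<d(x,x'')\le2$, let
$k_{x''x}\colon X_x\to X_{x''}$ shift by $2$ and fill the gap with $x''$.
Put $k_{xx}=\id$.
\end{definition}

There is a homotopy from $f_{x''x'}f_{x'x}$ to $k_{x''x}$ which takes
every path to one of its delays at all times. To obtain it, move the
time of the jump from $x''$ to $x'$ from $1$ to $2$. If $x''=x$, continue
by decreasing the shift from $2$ to $0$. The inequalities
\eqref{polytope} show that all these maps take values in the stated
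spaces.

By (M2) it makes sense to speak of the markers of $\gamma\in X_x$ in
$[W,a+2c]$. The \emph{label} $\lambda(\gamma,t)$ of such a marker is the
nonempty set of vertices at which $\gamma$ spends positive time during
$[t,t+1]$. Let $b(\gamma)$ be the image under $\gamma$ of the normalized
Lebesgue measure on $[a-K,a]$.

A compact semialgebraic set has a finite triangulation in which finitely
many given semialgebraic subsets are unions of open simplices
\cite[Theorem 9.2.1]{BCR}. We apply this to the sets
\[
 \{\gamma\in X_x:\ \gamma\text{ has a marker in }[j,j+1)
 \text{ with label }\Lambda\},
\]
for all integers $W\le j<a+2c$ and all $\Lambda\subset B(x,T)$. Then we
subdivide until $b$ varies by at most $1/K$ in $l^1$-norm on each closed
simplex.

The data involved depend only on a ball of fixed radius around $x$,
with its edges, the function $\xi$ and the order induced from $\Omega$.
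Up to unique isomorphism there are finitely many such balls. We make
this and all later choices once for each of them. Everything is then
Borel, and all matrices below take finitely many values.

For an open simplex $\sigma$, call $j$ a \emph{mark} of $\sigma$ if the
points of $\sigma$ have a marker in $[j,j+1)$, and write
$\lambda(\sigma,j)$ for its label. Distinct marks of $\sigma$ differ by
at least $c$. Let $b(\sigma)$ be the value of $b$ at the barycentre.

\begin{definition}
There is a \emph{step} from $\sigma$ to $\sigma'$ if some point in the
closure of $\sigma$ has a delay in an open simplex which has $\sigma'$ as
a face. (A simplex is a face of itself.) A matrix whose rows and columns
are indexed by simplices, possibly with further indices, has
\emph{order} $n$ if each nonzero entry leads from its column simplex to
its row simplex in at most $n$ steps.
\end{definition}

\begin{lemma}\label{step}
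Suppose there is a step from $\sigma$ to $\sigma'$. Then
$\norm{b(\sigma)-b(\sigma')}_1\le6/K$. For each mark $j\le a+2c-5$ of
$\sigma$ there is a mark $j'$ of $\sigma'$ with
\[
 j\le j'\le j+4,\qquad \lambda(\sigma',j')\subset\lambda(\sigma,j).
\]
\end{lemma}
\begin{proof}
A delay changes $b$ by at most $4/K$, and each of the two closed
simplices involved contributes at most $1/K$.

By (M2), every point in the closure of $\sigma$ has a marker in
$[j,j+1]$. Its label is contained in $\lambda(\sigma,j)$, since a vertex
with positive occupation time keeps this property under small
perturbations. A delay moves the marker to the right by at most $2$ and
preserves its label. Passing to a face increases the mark by $0$ or $1$
and can only shrink the label, by the same argument as before.
\end{proof}

\begin{proposition}\label{transfer}
There is an integral isomorphism $U$ with $\det U=\det A$, between based
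modules whose basis elements $z$ carry a simplex of $X_{p(z)}$, such
that $U$ and $U^{-1}$ have order $11$.
\end{proposition}
\begin{proof}
Let $C(X_x)$ be the simplicial chain complex, and let $\iota$ be its
inclusion into the singular complex $\Sing(X_x)$, defined by an order of
the vertices. There are a chain map $\varrho\colon\Sing(X_x)\to C(X_x)$
with $\varrho\iota=\id$ and a chain homotopy from $\iota\varrho$ to the
identity, both of which preserve every subcomplex of $X_x$. They are
constructed by induction on the dimension of a singular simplex, inside
the smallest subcomplex containing its image, using that $\iota$ is a
homology isomorphism for every subcomplex.

Put $F_{x'x}=\varrho(f_{x'x})_*\iota$ and
$K_{x''x}=\varrho(k_{x''x})_*\iota$. These chain maps have order $1$, as
does the boundary operator $\partial$, and $K_{xx}=\id$. The chain
homotopy $\iota\varrho\simeq\id$ and the homotopy
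$f_{x''x'}f_{x'x}\simeq k_{x''x}$ give a chain homotopy of order $2$ from
$F_{x''x'}F_{x'x}$ to $K_{x''x}$.

Let $C\otimes Z$ be the chain complex of based modules whose basis
elements are the pairs $(\sigma,z)$, with $z\in Z$ and $\sigma$ a simplex
of $X_{p(z)}$. Define $C\otimes Z'$ in the same way. Define chain maps
$\Phi\colon C\otimes Z\to C\otimes Z'$ and $\Psi$ in the opposite
direction by the blocks
\[
 \Phi(z',z)=A(z',z)\,F_{p(z')p(z)},\qquad
 \Psi(z,z')=A^{-1}(z,z')\,F_{p(z)p(z')} .
\]
Then $\Psi\Phi$ is homotopic to the map with blocks
\[
 \sum_{z'}A^{-1}(z'',z')A(z',z)\,K_{p(z'')p(z)},
\]
and this map is the identity. The same applies to $\Phi\Psi$. So there
are matrices $H$ and $H'$ of order $2$ with
$\partial H+H\partial=1-\Psi\Phi$ and
$\partial H'+H'\partial=1-\Phi\Psi$.

On the mapping cone $E$ of $\Phi$ the differential is
$d(v,w)=(\partial v+\Phi w,-\partial w)$. Put
$\kappa(v,w)=(H'v,\Psi v-Hw)$. One computes
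\[
 d\kappa+\kappa d=1+\nu,\qquad \nu(v,w)=\bigl((H'\Phi-\Phi H)w,\,0\bigr).
\]
Here $\nu^2=0$ and $\nu$ commutes with $d$. Hence
$\Gamma_0=\kappa(1-\nu)$ is a chain contraction of order $5$, and
$\Gamma=\Gamma_0d\Gamma_0$ is a chain contraction of order $11$. Since
$\Gamma_0^2$ commutes with $d$, we have $\Gamma^2=0$ and so
$(d+\Gamma)^2=1$. Let $U$ be $d+\Gamma\colon E_{\rm odd}\to E_{\rm ev}$.
Then $U^{\pm1}$ have order $11$, and $\ln\det U=t(\Phi)$.

The augmentations $\epsilon\colon C\otimes Z\to Z$ and
$\epsilon'\colon C\otimes Z'\to Z'$ are chain homotopy equivalences,
because each $X_x$ is contractible. Their cones are sums of finite
complexes, so $t(\epsilon)=t(\epsilon')=0$ by (D3). Finally
$\epsilon'\Phi=A\epsilon$ gives $t(\Phi)=t(A)=\ln\det A$.
\end{proof}

\section{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Let $A\colon Z\to Z'$ be an integral isomorphism. Join distinct points
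$p(z)$ and $p(z')$ by an edge whenever $A(z',z)$ or $A^{-1}(z,z')$ is
nonzero. This is a graph as in Situation \ref{graph}. We choose the
constants in the following order.
\begin{itemize}
\item Put $r=44$ and $c=5r$.
\item Proposition \ref{markers} provides an extension of $\Rel$, to
 which we pass, and the number $D$.
\item Proposition \ref{small} provides $\varepsilon$ for this $D$.
\item Choose $K\ge\max(3r,198/\varepsilon)$, large enough for
 Proposition \ref{markers}.
\end{itemize}
We are now in Situation \ref{trsit}. Let $U$ be as in Proposition
\ref{transfer} and put $V=U^{-1}$. A basis element $z$ inherits marks,
labels and the measure $b(z)$ from its simplex.

Consider a nonzero entry of $U$ or $V$ which leads from $z$ to $z'$. By
Lemma \ref{step}, each mark $j\le a+c$ of $z$ has a \emph{successor}: a
mark $j'\in[j,j+r]$ of $z'$ whose label is contained in that of $j$. For
matrices of order $33$ the same holds with $3r$ in place of $r$.

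\emph{Step 1: cutting at the age $a$.} In the source and in the target
of $U$, let $P_-$ be the coordinate projection onto the basis elements
with a mark in $[a-3r,a)$. Let $P_+$ be the one for $[a,a+r)$. Since
distinct marks are at least $5r$ apart, the successor property gives
\[
 P_+P_-=0,\qquad UP_-=(P_-+P_+)UP_-,\qquad P_-UP_+=0,
\]
and the same equations for $V$. Hence $U_-=P_-UP_-$ and $V_-=P_-VP_-$
are mutually inverse maps between the images of $P_-$. Put
\[
 U'=(1-P_+UV_-)\,U .
\]
The first factor is triangular with identity diagonal blocks, so
$\det U'=\det U$. The inverse of $U'$ is $V'=V(1+P_+UV_-)$. Both $U'$ and
$V'$ have order $33$. Moreover
\[
 U'P_-=UP_--P_+UV_-U_-=U_-,
\]
and consequently $V'P_-=V_-$.

\emph{Step 2: triangular form.} If $z$ has a mark in $[a-K,a)$, let $j$
be the last one, call $a-j$ the \emph{depth} of $z$, and let
$\lambda(z)$ be the label of $j$. Otherwise $z$ has infinite depth.

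Let $z$ have finite depth, and consider a nonzero entry of $U'$ or $V'$
from $z$ to $z'$. We claim that the successor $j'$ of $j$ is less than
$a$. If $j<a-3r$, this holds because $j'\le j+3r$. If $j\ge a-3r$, the
entry belongs to $U_-$ or $V_-$. Then $j'<a+r$, and $z'$ lies in the
image of $P_-$, so it has no mark in $[a,a+r)$.

So the depth of $z'$ is at most that of $z$. In case of equality $j'=j$
and $\lambda(z')\subset\lambda(z)$. Order the basis elements by depth
and, for equal finite depth, by the cardinality of $\lambda(z)$. This
divides them into finitely many classes, and both $U'$ and $V'$ are
block triangular. In particular the diagonal blocks of $U'$ are
isomorphisms, and their inverses are the diagonal blocks of $V'$.

\emph{Step 3: the diagonal blocks.} In a diagonal block of finite depth,
nonzero entries only join elements with the same label. The label
$\lambda(z)$ is a nonempty subset of $B(p(z),T)$. So such a block is
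block finite, and it has determinant $1$ by (D3).

If $z$ has infinite depth, the barycentre of its simplex has no marker
in $[a-K,a)$. By (M3) the support of $b(z)$ has diameter at most $D$. So
$b$ is a $D$-placement of the elements of infinite depth. By Lemma
\ref{step}, the corresponding diagonal block and its inverse have
propagation at most $33\cdot6/K\le\varepsilon$. This block has
determinant $1$ by Proposition \ref{small}.

By (D2) we conclude that $\det A=\det U=\det U'=1$.
\end{proof}

\section{Coarse invariance}\label{sec:coarse}

\begin{definition}
An \emph{$\Rel$-complex} $\Sigma$ is a Borel simplicial complex of
bounded degree whose vertex set is a based module, and whose components
have as vertex sets the preimages of the classes of $\Rel$. It is
\emph{uniformly contractible} if for each $r$ there is $r'$ such that
every ball of radius $r$ is null-homotopic in the concentric ball of
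radius $r'$.

Two $\Rel$-complexes are \emph{coarsely equivalent} if there are Borel
Lipschitz maps $\varphi$ and $\psi$ in both directions between their
vertex sets which preserve the classes, and whose two composites are at
bounded distance from the identity.
\end{definition}

Place each simplex over the point of $\Omega$ below its least vertex.
Then the simplicial chain complex of $\Sigma$ is a finite complex of
based modules, and $\tors(\Sigma)$ denotes its $L^2$-torsion.

\begin{proof}[Proof of Theorem \ref{coarse}]
The maps $\varphi$ and $\psi$ are uniformly finite-to-one. By uniform
contractibility they extend, one skeleton at a time, to chain maps which
send each simplex to a chain within bounded distance of the images of
its vertices. In the same way one constructs chain homotopies of bounded
displacement from both composites to the identity. Each choice depends
only on the isomorphism type of an ordered finite neighbourhood,
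together with the maps already defined on it, and there are finitely
many such types. So all these maps are integral matrices in the sense of
Definition \ref{based}.

We obtain a chain homotopy equivalence $f$, and $t(f)=0$ by Theorem
\ref{main}. The assertion follows from \eqref{torsformula}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{ume}]
By \cite[Theorem 2.3]{LSW} there are free measure preserving actions of
$G$ on $(X,\mu_X)$ and of $H$ on $(Y,\mu_Y)$, subsets $X_0\subset X$ and
$Y_0\subset Y$, and an isomorphism between the orbit relations
restricted to $X_0$ and to $Y_0$, with the following properties. Finitely
many translates of $X_0$ cover $X$, and likewise for $Y_0$. The
isomorphism and its inverse send pairs at bounded word distance to pairs
at bounded word distance. Finally
$I(G,H)=\mu_X(X_0)/\mu_Y(Y_0)$. Let $\Rel$ be the common restricted
relation, with the normalized measure.

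By Theorem \ref{groups} we may use any finite simplicial model of $BG$.
Put a copy of its universal covering on each $G$-orbit, and assign each
vertex, in a Borel way, to a point of $X_0$ at bounded distance. This
gives a uniformly contractible $\Rel$-complex $\Sigma_G$. By invariance
of $\mu_X$, moving the vertices does not change traces. So the spectral
density functions of $\Sigma_G$ are those of $EG$ divided by
$\mu_X(X_0)$, and the same holds for the $L^2$-torsion.

Construct $\Sigma_H$ in the same way. The properties listed above say
that $\Sigma_G$ and $\Sigma_H$ are coarsely equivalent. By Theorem
\ref{coarse}, $EH$ is det-$L^2$-acyclic and
\[
 \frac{\tors(EG)}{\mu_X(X_0)}=\frac{\tors(EH)}{\mu_Y(Y_0)} .\qedhere
\]
\end{proof}

\begin{remark}
L\"uck, Sauer and Wegner conjecture the same formula for arbitrary
measure equivalences \cite[Conjecture 1.2]{LSW}. We do not prove this.
Lemma \ref{centres} needs a graph of bounded degree which contains the
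supports of both $A$ and $A^{-1}$, and a general measure equivalence
does not provide one.
\end{remark}

\section{Algebraic coefficients}

For rings of algebraic integers, Theorem \ref{main} takes the form of a
product formula.

\begin{corollary}
Let $k$ be a number field with ring of integers $\mathcal O$, and let
$A$ be an isomorphism over $\mathcal O$ between based modules, for
example a matrix in $Gl(n,\mathcal O\pi)$ for any group $\pi$. Then
\[
 \prod_{\sigma\colon k\to\C}\det\sigma(A)=1 .
\]
\end{corollary}
\begin{proof}
A $\Z$-basis of $\mathcal O$ turns $A$ into an integral isomorphism.
Over $\C$, this is conjugate to $\bigoplus_\sigma\sigma(A)$ by the
constant matrix which diagonalizes the action of $\mathcal O$ on
$\mathcal O\otimes\C$. Apply Theorem \ref{main}.
\end{proof}

\begin{remark}
The matrix of \cite{OAIdet} is integral and invertible over $\Q\pi$, and
its determinant is less than $1$. So Theorem \ref{main} does not extend
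to the inequality $\det A\ge1$ under the weaker assumption that the
inverse is rational. Our proof shows where this breaks down. The finite
blocks into which $A$ is cut are built from both $A$ and $A^{-1}$, and
they need not be integral when only one of the two is.
\end{remark}

\end{document}
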